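# Hyperbolic counterexamples to the Strong Slope Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Strong Slope Conjecture predicts that the two leading coefficients of the degree of the colored Jones polynomial are the boundary slope and the Euler characteristic per sheet of an essential surface. We show that it fails for infinitely many hyperbolic knots, all of them closures of explicit 9-strand braids.

On the quantum side, the dominant part of the state sum is an odd theta series. It vanishes for every color, which lowers the linear term of the degree. On the topological side, we bound the Euler characteristic of every essential surface with the Jones slope by studying the action on its dual tree. The bound misses the predicted value by two per sheet.

**Contents.** 1. Introduction. 2. Braids and blocks. 3. The degree of the Jones polynomial. 4. Actions on trees. 5. Surfaces of slope $2A$. 6. Proof of Theorem 1.5. 7. What remains of the conjecture?

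## 1. Introduction

Let $K$ be a knot in $S^3$ with exterior $E$. We call a two-sided properly embedded surface in $E$ *essential* if each component is incompressible, boundary-incompressible, and neither a sphere nor boundary-parallel. A one-sided surface is essential when the frontier of its regular neighborhood is. If the boundary of $S$ has slope with denominator $d$, then $S$ has $d\,|\partial S|$ *sheets*.

Let $J_K(N)\in\mathbb Z[q^{\pm1/2}]$ be the colored Jones polynomial, normalized so that the unknot has the value
$$[N]=\frac{q^{N/2}-q^{-N/2}}{q^{1/2}-q^{-1/2}}.$$
Garoufalidis [G2] showed that for large $N$ its highest degree is
$$\deg J_K(N)=a(N)N^2+b(N)N+c(N),$$
where $a,b,c$ are periodic. The values of $4a$ are the *Jones slopes*. We use the standard convention, in which the right-handed trefoil has $4a=6$.

The Slope Conjecture [G1] says that Jones slopes are boundary slopes. Kalfagianni and Tran added an interpretation of the next term.

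**Strong Slope Conjecture** [KT]**.** *Every Jones slope of $K$ is the boundary slope of an essential surface whose Euler characteristic, divided by its number of sheets, is one of the values of $2b$.*

This holds for adequate knots [FKP, KT], for graph knots [BMT], and for many Montesinos knots [GLV]. Dunfield and Garoufalidis [DG] used their incompressibility criterion to supply surfaces for the Slope Conjecture for a large class of 2-fusion knots. To confirm either conjecture one needs a single surface, whereas to refute one requires control of all of them. Our main result is

**1.1. Theorem.** *The Strong Slope Conjecture fails for infinitely many hyperbolic knots. For each of these knots the functions $a$, $b$ and $c$ are constant, the Jones slope $4a$ is an even integer, and every essential surface $S$ with this slope has*
$$\chi(S)/|\partial S|\ \ge\ 2b+2 .$$

We know of no earlier hyperbolic counterexample. The surface $S$ is allowed to be disconnected or one-sided. Since $b$ is constant, it does not matter which residue class of $N$ the conjecture is taken to refer to.

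### 1.2. The knots

Let $\Delta_{i,j}$ be the left-handed half twist on the strands $i,\dots,j$ of a braid. For odd integers $A,r,u\ge3$, let $K(A,r,u)$ be the closure of the 9-braid
$$\beta=\Delta_{6,9}^{-9A-4}\;\Delta_{6,7}^{\,r}\;\Delta_{5,9}^{-4A-4}\;\Delta_{5,7}^{\,u}\;\Delta_{1,9}^{3A+2},\tag{1.3}$$
read from left to right. Its permutation is the cycle $(1\,9\,5\,3\,7\,2\,8\,4\,6)$, so the closure is a knot.

**1.4. Theorem.** *For $K=K(A,r,u)$ and all large $N$,*
$$\deg J_K(N)=\frac A2N^2-\frac{9A+r+3u+1}{2}\,N+10A+\frac{r+3u+7}{2}.$$

**1.5. Theorem.** *Fix algebraically independent positive real numbers $\rho_2,\rho_3$. Take a sequence of odd triples $(A,r,u)$ with $A\to\infty$, $r/A\to\rho_2$ and $u/A\to\rho_3$. For all but finitely many of them, $K(A,r,u)$ is hyperbolic and every essential surface $S$ of slope $2A$ satisfies*
$$\chi(S)/|\partial S|\ \ge\ 1-9A-r-3u .$$

Theorem 1.4 gives $4a=2A$ and $2b=-1-9A-r-3u$. Knots with different $A$ have different Jones slopes, so Theorem 1.1 follows from these two results.

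### 1.6. Technical results

Cancellation among the leading terms of a state sum appears in the work of Garoufalidis and van der Veen on 2-fusion knots [GV] and of Lee and van der Veen on pretzel knots [LV]. A cancellation along only some residue classes of $N$ need not contradict the conjecture. The exponents in (1.3) are chosen so that it happens for all $N$.

For Theorem 1.5, we cut a link complement into the blocks that Agol [A] associates to a path of pants decompositions. In the spirit of Culler and Shalen [CS], we then work with the tree dual to $S$ rather than with $S$ itself. Proposition 4.6 says that five translation lengths nearly form a critical point of a quadratic form whose value is the slope. It is a quantitative relative of Hatcher's intersection argument [H]. Once these lengths are known, we map $\widetilde E$ to the tree by hand and count saddles.

### 1.7. Outline of contents

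Section 2 describes the blocks and shows that the knots are hyperbolic. Section 3 proves Theorem 1.4. Section 4 studies actions of the knot group on trees, and Section 5 specializes to surfaces of slope $2A$. Section 6 completes the proof of Theorem 1.5, and Section 7 discusses the limits of our results.

## 2. Braids and blocks

Let $D$ be a round disc with nine equally spaced holes centered on the real axis. The components of $D\cap\mathbb R$ are the *seams*. We realize $\Delta_{i,j}$ by rigidly turning a round disc containing the holes $i,\dots,j$, and shearing in a thin collar around it. The exterior $E$ is the mapping torus of $\beta$ together with a solid torus around the braid axis. We refer to the circle direction as *time*.

Exactly one factor of $\beta$ turns $w$ strands, for each $w\in\{2,3,4,5,9\}$. Write $g_w$ for half of its exponent:
$$g_2=\frac r2,\quad g_3=\frac u2,\quad g_4=-\frac{9A+4}2,\quad g_5=-2A-2,\quad g_9=\frac{3A+2}2 .$$
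We also set
$$\sigma=\sum_w g_ww^2=2r+\frac{9u}{2}-\frac A2-1.$$
Sums over $w$ always run over these five values.

### 2.1. A path of pants decompositions

A bracketing of the holes gives a pants decomposition of $D$ by round circles. We follow $\beta$ through the sequence below, in which each *move* replaces one circle.

| After | Bracketing |
|---|---|
| the start, and the first three factors of $\beta$ | $((12)(34))\ \ (5((67)(89)))$ |
| move $B_5$ | $((12)(34))\ \ ((5(67))(89))$ |
| move $B_3$ | $((12)(34))\ \ (((56)7)(89))$ |
| the factor $\Delta_{5,7}^u$ | $((12)(34))\ \ ((5(67))(89))$ |
| move $B_5'$ | $((12)(34))\ \ (5((67)(89)))$ |
| move $B_9$ | $(((12)(34))5)\ \ ((67)(89))$ |
| the factor $\Delta_{1,9}^{3A+2}$ | $((12)(34))\ \ (5((67)(89)))$ |

Follow a circle from the move that creates it to the move that removes it, going around the mapping torus as often as needed. It sweeps out an annulus. There are exactly four such annuli, and we call the corresponding loops $c_2,c_3,c_4,c_5$, according to the number of holes they enclose. For instance, $c_2$ is created as $(56)$ and then occupies the positions
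$$(67),\ (34),\ (67),\ (89),\ (12),\ (89),\ (67).$$

Let $c_9$ be the outer boundary of $D$, and let $c_1$ denote the boundary of a hole, which is a meridian of $K$. For $w>1$, the loop $c_w$ bounds the turned disc exactly once in its life, and that disc makes $g_w$ full turns.

Each move takes place in a four-holed sphere with three inner boundary loops in a row. It replaces the circle around one adjacent pair by the circle around the other. Thus a move involves six loops. The four-holed sphere times an interval is a *block*, which we name after its move. The seams cut the four-holed sphere into two octagons, and they cut each pair of pants into two hexagons.

Each pair of pants also persists from one move to another. Say that it has *type* $(w;w',w'')$ if its outer loop is $c_w$ and its inner loops are $c_{w'}$ and $c_{w''}$. There are eight in all.

| Type | Runs |
|---|---|
| $(2;1,1)$ | from $B_3$ to $B_3$ |
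| $(3;1,2)$, twice | from $B_5$ to $B_3$, and from $B_3$ to $B_5'$ |
| $(5;1,4)$, twice | from $B_5'$ to $B_9$, and from $B_9$ to $B_5$ |
| $(9;4,5)$ | from $B_9$ to $B_9$ |
| $(4;2,2)$ | from $B_5'$ to $B_5$ |
| $(5;3,2)$ | from $B_5$ to $B_5'$ |

**2.2. Lemma.** *The knot $K(A,r,u)$ is hyperbolic when $A$, $r$ and $u$ are all large.*

*Proof.* Remove from $E$ the braid axis and one level copy of each of $c_2,\dots,c_5$. The resulting manifold $X$ depends only on the parities of the exponents in (1.3), which are fixed. It consists of the four blocks glued along pairs of pants.

Each block is the double of a regular ideal octahedron along alternate faces, with the pants totally geodesic, so $X$ is hyperbolic [A, §2]. We recover $E$ by Dehn filling five cusps, along slopes which go to infinity with the $|g_w|$. Now apply Thurston's Dehn surgery theorem [T]. ∎

## 3. The degree of the Jones polynomial

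Put $n=N-1$ and $C(x)=x(x+2)/4$. Let $V_x$ be the irreducible $U_q(\mathfrak{sl}_2)$-module of dimension $x+1$. We use the following facts from recoupling theory [KR], with $q$ real and positive.

- A bracketing gives an orthonormal basis of $\mathrm{Hom}(V_x,V_n^{\otimes w})$. It is indexed by the labelings of the circles that satisfy the triangle and parity conditions on each pair of pants.
- A move changes the basis by a real orthogonal matrix, given by the $q$-Racah formula.
- The half twist takes a basis vector to the one with the reversed bracketing, multiplied by $(-1)^{(wn-x)/2}q^{(C(x)-wC(n))/2}$.

We take the trace of $\beta$ using the sequence in Section 2.1. A diagonal entry is nonzero only if the label of each loop is constant throughout its life. After correcting the framing, we get
$$J_K(N)=q^{-\sigma C(n)}\sum_x\pm\,[x_9+1]\,W(x)\,q^{\sum_w g_wC(x_w)} .\tag{3.1}$$
Here $x=(x_2,x_3,x_4,x_5,x_9)$ runs over the labelings of the five loops, and $W(x)$ is a product of four entries of orthogonal matrices. In particular $|W(x)|\le1$. So as $q\to\infty$, the summand is $O(q^{F(x)})$, where
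$$F(x)=\frac{x_9}2+\sum_wg_wC(x_w).$$

The *main terms* are those with
$$x=(2n,\ 3n,\ 2k,\ 2k+n,\ 4k+n),\qquad 0\le k\le2n .$$
Define
$$G(m)=\frac{3A-2}{8}m^2-\frac{15A}4m+\frac{49A}8,\qquad F_0=g_2C(2n)+g_3C(3n)+G(n).$$

**3.2. Lemma.** *The $k$th main term has $F=F_0-\frac A2(k-n+\frac72)^2$. When $n$ is large, all other terms have $F\le F_0-2n$.*

*Proof.* Note that $C(x)-C(x-2)=x$. We have $x_2\le2n$ and $x_3\le3n$. If either inequality is strict, then $g_2C(x_2)+g_3C(x_3)$ is at least $2n$ below its maximum.

We also have $x_9\le x_4+x_5$ and $n\le x_4+x_5$. If the first of these is strict, then replacing $x_9$ by $x_4+x_5$ increases $F$ by at least $g_9n\ge2n$.

It remains to consider $(x_4,x_5,x_9)=(2k,2k+m,4k+m)$, where $k\ge 0$, $m\le n$ and $m\equiv n \pmod 2$. These three labels contribute to $F$ the amount
$$-\frac A2k^2+A\Big(m-\frac72\Big)k-\Big(\frac A2+1\Big)C(m)+\frac m2\;=\;G(m)-\frac A2\Big(k-m+\frac72\Big)^2 .$$
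Taking $m=n$ gives the first claim. If $m<0$, the left side is at most $(A+2)/8$. If $0\le m\le n-2$ and $n$ is large, then convexity of $G$ gives $G(m)\le G(n-2)$. Finally,
$$G(n)-G(n-2)=\frac{3A-2}2(n-1)-\frac{15A}2,$$
which exceeds $2n$ for large $n$. ∎

*Proof of Theorem 1.4.* Consider the $k$th main term. The only sign comes from the odd power of $\Delta_{6,9}$, and it is $(-1)^k$.

The moves $B_3$ and $B_9$ contribute $1$ to $W$, since they involve only highest weight vectors. The moves $B_5$ and $B_5'$ contribute the same matrix entry. Because $x_3=x_2+n$, Racah's sum for this entry has a single term, and we find
$$W=\frac{[2n]!\,[2k+1]!\,[3n+k+1]!\,[n+k]!}{[3n]!\,[n+2k+1]!\,[2n+k+1]!\,[k]!}.$$

Write $y=q^{-1}$ and $(y)_m=(1-y)\cdots(1-y^m)$, so that $[m]!=q^{m(m-1)/4}(y)_m/(1-y)^m$. The four arguments in the numerator of $W$ have the same sum, and the same sum of squares, as those in the denominator. So we may replace each $[m]!$ by $(y)_m$.

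Next, $(y)_m=(y)_\infty\big/\prod_{j>m}(1-y^j)$. Hence $[x_9+1]W=q^{x_9/2}\,\omega_k/(1-y)$, where $\omega_k$ is a power series in $y$ with
$$\omega_k=1-\frac{y^{k+1}}{1-y}+O\big(y^{2\min(k,n)}\big).$$
The second term comes from the factor $1/(y)_k$.

Substituting $k=n-4+i$, the main terms add up to
$$\pm\frac{q^{F_0}}{1-y}\sum_i(-1)^i\,y^{A(i-1/2)^2/2}\,\omega_{n-4+i}.$$
For large $n$, the terms with $|k-n|\ge n/4$ are $O(y^{3n/2})$. So up to an error $O(y^{3n/2})$, the last sum equals
$$\sum_{i\in\mathbb Z}(-1)^iy^{A(i-1/2)^2/2}\;-\;\frac{y^{n-3}}{1-y}\sum_{i\in\mathbb Z}(-1)^iy^{A(i-1/2)^2/2+i}.\tag{3.3}$$

The first series is zero, since $i\mapsto1-i$ reverses the sign of each term. As $A\ge3$, the lowest power of $y$ in the second series is $y^{A/8}$, and it occurs only for $i=0$. So the sum of the main terms has degree $F_0-n+3-A/8$ in $q$.

By Lemma 3.2, the other terms have smaller degree once $n$ is large. Therefore
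$$\deg J_K(N)=F_0-\sigma C(n)-n+3-\frac A8 .$$
Putting $n=N-1$ gives the stated formula. ∎

## 4. Actions on trees

Let $S$ be a two-sided essential surface in $E$ with integer slope $s$. The group $\pi_1(E)$ acts on the tree $T$ dual to $S$, whose edges we give length one. A peripheral subgroup preserves a line in $T$. It translates this line by the intersection number with $\partial S$, where the curves of $\partial S$ are oriented in parallel.

From now on, $x_w$ denotes the translation length of $c_w$. In particular $x_1=|\partial S|>0$. Let $M$ be the largest of the six lengths. In this section the constants implied by $O(\cdot)$ are absolute.

We use some standard facts about isometries of trees [CM, P, Se]. An isometry $g$ has a translation length $\ell(g)$ and a characteristic subtree $T_g$, which is its axis or its fixed set. We have
$$d(z,gz)=\ell(g)+2d(z,T_g).$$
If $T_g$ and $T_h$ are disjoint, then
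$$\ell(g^{-1}h)=\ell(g)+\ell(h)+2d(T_g,T_h).$$
Finally, finitely many subtrees which meet pairwise have a common point.

### 4.1. Base points

Lift an octagon of a block to the universal cover. This determines lifts of the six loops of the block, and hence six elements of $\pi_1(E)$. If $\gamma_1,\gamma_2,\gamma_3$ are the inner loops, then the six elements are the products of consecutive $\gamma_i$. A *base point* is a point of $T$ which is moved at most $M$ by each of $\gamma_1$, $\gamma_1\gamma_2$ and $\gamma_1\gamma_2\gamma_3$.

Base points exist. Indeed, if $g$ and $h$ are two of these three elements, then $g$, $h$ and $g^{-1}h$ all have length at most $M$. By the formulas above, the subtrees of points moved at most $M$ by $g$ and by $h$ meet. So all three such subtrees meet.

Choose a base point for each block, and extend equivariantly. A base point is moved $O(M)$ by any word of bounded length in the $\gamma_i$. So passing to an adjacent lifted octagon changes it by $O(M)$.

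Now let $p$ be one of the eight pairs of pants. Follow a lift of one of its hexagons through time, and let $z$ and $z'$ be the base points at the beginning and the end. Suppose that a boundary loop $c$ of $p$ has positive length. We define $t_p(c)$ to be the signed distance along the axis of $c$ from the projection of $z$ to the projection of $z'$. All loops are given the same orientation in the plane.

**4.2. Lemma.** *There is an absolute constant $L$ such that the following holds when $d(z,z')\ge LM$. Apart from a length $O(M)$ at each end, the segment $[z,z']$ lies in the characteristic subtrees of all three boundary loops of $p$. If $p$ has type $(w;w',w'')$, then there are signs with*
$$\epsilon x_w=\epsilon'x_{w'}+\epsilon''x_{w''}.\tag{4.3}$$
*For each boundary loop $c$ of positive length, $t_p(c)$ equals $d(z,z')$ times the corresponding sign, up to $O(M)$.*

*Proof.* Each of the three subtrees comes within $O(M)$ of both $z$ and $z'$, so it contains the middle part of $[z,z']$. Each loop therefore acts on that part as a translation. The outer loop is the product of the inner ones, and applying this relation to the midpoint gives (4.3). ∎

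We call such a pair of pants *long*. If $p$ is not long, then $t_p(c)=O(M)$.

### 4.4. The twisting equations

Suppose $w>1$ and $x_w>0$. Take a point where $c_w$ crosses a seam at the time it is created, and follow it in two ways: just inside $c_w$, and just outside. The inner track is carried along when the disc bounded by $c_w$ turns, and the outer track is not. So at the end of the life of $c_w$, the two tracks differ by $g_w$ turns.

Lift both tracks, and record the projections to the axis of $c_w$ of the base points that they pass. The projection changes by $t_p(c_w)$ along a pair of pants $p$, and by $O(M)$ in a block. For one of the two choices of planar orientation, which we now fix, this gives
$$\sum_{c_w\text{ outer in }p}t_p(c_w)\;-\sum_{c_w\text{ inner in }p}t_p(c_w)\;=\;g_wx_w+O(M).\tag{4.5}$$
This also holds for $w=9$. There the outer track is a meridian of the braid axis, which is trivial in $\pi_1(E)$.

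In the same way, we can follow a seam along $\partial E$. A left-handed full turn of a disc with $w$ strands changes the framing of this curve by $-w^2$, so its framing is $-\sigma$. Hence the sum of $t_p(c_1)$, over all occurrences of $c_1$ as an inner loop, is
$$\pm\,x_1(s+\sigma)+O(M).$$
The sign depends only on our orientation conventions, and it is $+$. To see this, take the action on a line given by abelianization, where $s=0$ and $x_w=w$. Then multiply (4.5) by $w$ and add; the sum of the $t_p(c_1)$ comes out as $\sum_w g_ww^2=\sigma$.

Let $V\subset\mathbb R^6$ be the subspace cut out by the equations (4.3) of the long pants, together with the vanishing of each coordinate for which $x_w=0$. Thus $x=(x_1,x_2,x_3,x_4,x_5,x_9)$ lies in $V$. There are only finitely many possibilities for $V$.

**4.6. Proposition.** *For every $v\in V$,*
$$\sum_wg_w\,x_w\,v_w=(s+\sigma)\,x_1v_1+O(M|v|).$$

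*Proof.* Multiply (4.5) by $v_w$, multiply the equation for $\partial E$ by $-v_1$, and add. Loops of length zero can be ignored, since $v_w=0$ for them.

Collect the terms of the left side by pairs of pants. A pair of pants that is not long contributes $O(M|v|)$. A long one contributes
$$d(z,z')\,(\epsilon v_w-\epsilon'v_{w'}-\epsilon''v_{w''})+O(M|v|),$$
and the expression in parentheses is zero because $v\in V$. ∎

## 5. Surfaces of slope $2A$

Fix a sequence of triples as in Theorem 1.5. Suppose that each knot in the sequence has a two-sided essential surface of slope $s=2A$, and let $x$ be its vector of lengths.

**5.1. Proposition.** *Along the sequence, $x/x_1\to(1,2,3,2,3,5)$.*

*Proof.* It is enough to find this limit along some subsequence of any given subsequence. So we may assume that $V$ is fixed and that $x/M$ converges to a vector $\xi\ne0$ with nonnegative entries. Define the quadratic forms
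$$H=\rho_2x_2^2+\rho_3x_3^2+\Phi,\qquad \Phi=3x_9^2-4x_5^2-9x_4^2 .$$
Multiply Proposition 4.6 by $2/(AM)$ and pass to the limit. Writing $H(\cdot,\cdot)$ for the associated bilinear form, we get
$$H(\xi,v)=(4\rho_2+9\rho_3+3)\,\xi_1v_1\qquad\text{for all }v\in V.\tag{5.2}$$

*Step 1: the form $H$ is nondegenerate on $V_0=V\cap\{x_1=0\}$.* Its discriminant is a polynomial in $\rho_2,\rho_3$ with rational coefficients, so we need only show that this polynomial is nonzero. Letting the two variables go to infinity together, it suffices to show that $\Phi$ is nondegenerate on $V_0\cap\{x_2=x_3=0\}$.

This subspace is cut out by some of the equations
$$x_4=0,\quad x_5=0,\quad x_9=0,\quad x_5=\pm x_4,\quad x_9=\pm x_4\pm x_5.$$
Up to changes of sign, the planes that occur are the coordinate planes, the plane $x_5=x_4$, and the plane $x_9=x_4+x_5$. The restriction of $\Phi$ to the last of these is
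$$\Psi=-x_5^2+6x_4x_5-6x_4^2 .$$
So $\Phi$ is nondegenerate on each of these planes, as well as on the whole space.

Up to changes of sign, the lines that occur are the coordinate axes and those spanned by
$$(x_4,x_5,x_9)=(0,1,1),\ (1,0,1),\ (1,1,0),\ (1,1,2).$$
On these four vectors $\Phi$ takes the values $-1,-6,-13,-1$. This completes Step 1.

By (5.2), the vector $\xi$ is $H$-orthogonal to $V_0$, so it does not lie in $V_0$. Rescale it so that $\xi_1=1$. Then $\xi$ is the unique critical point of $H$ on the affine space $V\cap\{x_1=1\}$, and
$$H(\xi)=4\rho_2+9\rho_3+3 .\tag{5.3}$$

*Step 2: $\xi_2=2$ and $\xi_3=3$.* The critical value of $H$ on $V\cap\{x_1=1\}$ is a rational function of $\rho_2,\rho_3$ with rational coefficients. Its partial derivatives are $\xi_2^2$ and $\xi_3^2$. Since $\rho_2$ and $\rho_3$ are algebraically independent, (5.3) is an identity of rational functions. Differentiating it gives the claim.

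*Step 3: $(\xi_4,\xi_5,\xi_9)=(2,3,5)$.* We now know that $\Phi(\xi)=3$, and that $\xi$ is a critical point of $\Phi$ on $V\cap\{x_1=1,\ x_2=2,\ x_3=3\}$.

If no defining equation of $V$ involves $x_9$, then $\xi_9=0$. So in any case $\xi_9$ is one of $0$, $|\xi_4-\xi_5|$ and $\xi_4+\xi_5$. The first two give $\Phi(\xi)\le0$, and so does the third if $\xi_4\xi_5=0$.

Hence $\xi_4$ and $\xi_5$ are positive, and $x_9=x_4+x_5$ is the only defining equation that involves $x_9$. It follows that $(\xi_4,\xi_5)$ is a critical point of $\Psi$ on an intersection of some of the six lines below. These come from the pants of types $(4;2,2)$, $(5;3,2)$ and $(5;1,4)$.

| Line | Critical value of $\Psi$ |
|---|---|
| $x_4=4$ | $48$ |
| $x_5=1$ | $1/2$ |
| $x_5=5$ | $25/2$ |
| $x_4+x_5=1$ | $3/13$ |
| $x_5=x_4-1$ | no critical point with $x_4>0$ |
| $x_5=x_4+1$ | $3$, at the point $(2,3)$ |

On the whole plane, the only critical point is the origin. In the open quadrant, the lines cross at $(4,1)$, $(4,3)$, $(4,5)$, $(2,1)$ and $(6,5)$, and $\Psi$ is negative at each of these. So the value $3$ occurs only at $(2,3)$. ∎

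## 6. Proof of Theorem 1.5

Hyperbolicity is Lemma 2.2. Replacing a one-sided surface by the frontier of its regular neighborhood does not change $\chi(S)/|\partial S|$. So we may assume that we are in the situation of Section 5, with $A$ as large as we like.

By Proposition 5.1, all the loops have positive length. The pants of types $(4;2,2)$ and $(5;3,2)$ satisfy the strict triangle inequalities, and we call them *strict*. They cannot be long. We call the other six pairs of pants *tight*. For a tight pair of pants, (4.3) can hold only if all three signs are equal. So its three numbers $t_p(c)$ agree up to $O(M)$, and we write $t_p$ for the one belonging to the outer loop.

For $w=2,3,5,9$, let $t_w$ be the sum of the $t_p$ over the tight pants with outer loop $c_w$. Up to errors $O(M)$, the equations (4.5) become
$$t_9=g_9x_9,\quad t_5-t_9=g_5x_5,\quad -t_5-t_9=g_4x_4,\quad t_3=g_3x_3,\quad t_2-t_3=g_2x_2 .\tag{6.1}$$
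Since $3g_5+5g_9=3A/2-1$, there is a $\delta>0$, independent of $A$, such that all four $t_w$ exceed $\delta AM$. In particular, each tight type includes a long pair of pants. So we have exactly
$$x_2=2x_1,\quad x_3=3x_1,\quad x_5=x_4+x_1,\quad x_9=x_4+x_5 .\tag{6.2}$$

### 6.3. Frames

To remove the errors from (6.1), we replace base points with something more precise. Let $\Sigma$ be one of the pairs of pants or one of the four-holed spheres. A *frame* on $\Sigma$ assigns a point of $T$, equivariantly, to each lift of a seam, subject to one condition. For each lift of one of the three or six loops of $\Sigma$, the seams that it meets go in order to points of its axis, each half a translation length ahead of the last.

A frame on a four-holed sphere restricts to frames on its four pairs of pants. In a pair of pants, the seam joining the two inner loops is the *middle* seam.

**6.4. Lemma.**

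(a) *A strict pair of pants has exactly one frame. Each seam goes to the midpoint of the intersection of the axes of the two loops that it joins.*

(b) *Frames on a tight pair of pants correspond, via the middle seam, to the points where the two inner axes meet. Moving this point forward by $t$ moves every seam forward by $t$ along each of its axes.*

*Proof.* Let $g$ and $h$ be the inner loops, lifted so that they meet a common lift of the middle seam. By the standard description of a product of two hyperbolic isometries [P], their axes meet. In case (b) they overlap in the same direction, possibly in a single point. In case (a) they overlap in opposite directions, along a segment of length $\frac12(\ell(g)+\ell(h)-\ell(hg))$.

Let $z_1$ be any point of the overlap in case (b), and its midpoint in case (a). Let $z_0$ lie half a translation length behind $z_1$ on the axis of $g$. Let $z_2$ lie half a translation length ahead of $z_1$ on the axis of $h$. The outer loop $hg$ takes $g^{-1}z_1$ to $hz_1$. So its axis runs along $[g^{-1}z_1,hz_1]$ and contains $z_0$ and $z_2$, at distance $\ell(hg)/2$ from each other. Thus these three points define a frame. As a frame is determined by $z_1$, this proves (b).

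In case (a), the three points of any hexagon in any frame span a tripod with three nontrivial legs. Two axes joined by a seam share one leg on each side of the point of that seam. These legs have equal length, and the axes separate at their ends. So the point is the midpoint of the overlap, and the frame is unique. ∎

**6.5. Lemma.** *Each block has a frame, and these can be chosen so that in every tight pair of pants, the final frame is ahead of the initial one.*

*Proof.* First consider $B_3$. Two tight pairs of pants arrive there and two leave. Suppose that both arriving ones have $t_p\ge\delta AM/3$. One of them is bounded by two of the inner loops and their product. The other is bounded by that product, the third inner loop and the outer loop.

Each gives a long segment on the axis of the product, lying just behind the base point. So the axes of all three inner loops share a segment $J$, which they translate in the same direction. Its length is at least $\delta AM/3-O(M)$, and it ends within $O(M)$ of the base point. If both leaving pants have $t_p\ge\delta AM/3$, we get in the same way a segment just ahead of the base point.

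Any point of $J$ that is not close to its ends is again a base point. Up to $O(M)$, sliding the base point backward along $J$ does not change $t_2$, and it transfers length from the arriving pants of type $(3;1,2)$ to the leaving one. Sliding forward does the opposite. Recall that (6.1) holds for every choice of base points.

Now choose the base point so that the difference between the two $t_p$ of type $(3;1,2)$ is within $M$ of its infimum in absolute value. The larger of the two exceeds $\delta AM/2$, so we are free to slide in the direction that evens them out. Hence the difference is $O(M)$, and both exceed $\delta AM/3$.

The same argument applies to $B_9$, with the type $(9;4,5)$ in place of $(2;1,1)$ and the type $(5;1,4)$ in place of $(3;1,2)$. So we may assume that all six tight pants have $t_p\ge\delta AM/3$.

In $B_3$ and in $B_9$, all six loops translate $J$ in the same direction. We get a frame by placing four points on $J$ near the base point, with gaps equal to half the lengths of the three inner loops.

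Next consider $B_5$. Its inner loops are a hole $\mu$ and two copies $g,h$ of $c_2$, with $g$ next to $\mu$. Let $f$ be the copy of $c_4$ that surrounds $g$ and $h$. Give the strict pants bounded by $f,g,h$ its frame. The seam between $f$ and $g$ goes to the midpoint $z$ of the segment $I=T_f\cap T_g$. This segment lies within $O(M)$ of the base point, and $f$ and $g$ translate it in the same direction.

The tight pants with inner loops $\mu,f$ arrives at $B_5$, so $T_\mu\cap T_f$ extends far behind $I$. The tight pants with inner loops $\mu,g$ leaves $B_5$, so $T_\mu\cap T_g$ extends far ahead of $I$. The three axes meet pairwise, so $T_\mu$ contains a point of $I$. By convexity it contains all of $I$.

In particular $z\in T_\mu$. By Lemma 6.4(b), the point $z$ determines frames on both tight pants. Both send the seam on the far side of $\mu$ to the point half a translation length behind $z$ on $T_\mu$. Together with the strict frame, they verify the frame condition for all six loops. The block $B_5'$ is the same, with time reversed.

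All of these frames lie within $O(M)$ of the base points. So each $t_p$ changes by only $O(M)$, and remains positive. ∎

From now on, $t_p>0$ denotes the exact distance between the initial and final frames of a tight pair of pants. The two frames of a strict pair of pants are equal, by Lemma 6.4(a).

Repeat the argument of Section 4.4, recording the points that the frames assign to the seams. Now no error occurs in the blocks, and half a turn around a loop corresponds to exactly half its translation length. Hence (6.1) holds exactly.

Adding the first three equations of (6.1), with the first counted twice, gives $g_4x_4+g_5x_5+2g_9x_9=0$. By (6.2), this says that $-\frac A2x_4+Ax_1=0$. So $x=(1,2,3,2,3,5)\,x_1$, and
$$t_2+t_3+t_5+t_9=(2g_2+6g_3+3g_5+10g_9)\,x_1=(r+3u+9A+4)\,x_1 .\tag{6.6}$$

### 6.7. A surface dual to the same tree

We now define an equivariant map $\varphi\colon\widetilde E\to T$, one fiber at a time.

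Give each strict pair of pants its frame at all times. In each tight pair of pants, slide the frame steadily from its initial position to its final one. At each time, collapse every lifted hexagon onto the tripod spanned by its three points, so that each boundary arc runs monotonically along its axis.

The two sides of a loop give two monotone parametrizations of the same axis, which differ by a translation. Interpolate linearly between them in the collar of the loop. At the time of a move, the maps for the old and the new decompositions agree up to isotopy, since both collapse each octagon onto the tree spanned by its four points. Finally, extend over the solid torus around the braid axis so that the level sets are meridian discs.

Orient the edges of $T$ invariantly. For $\theta\in(0,1)$, mark the point at distance $\theta$ along every edge. For all but finitely many $\theta$, the preimage of the marked points descends to a compact two-sided surface $F_\theta\subset E$.

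A generic fiber meets $F_\theta$ in arcs, and in each pair of pants these arcs join distinct boundary loops. So an arc heading inward never turns back, and it must end on $\partial E$. Hence every component of $F_\theta$ has boundary. The boundary curves are essential in $\partial E$, so no component is a disc.

The arcs change only when the middle seam of a tight pair of pants passes a marked point, and each such passage is one saddle. Averaged over $\theta$, the number of saddles in $p$ is $t_p$. There are also $x_9=5x_1$ meridian discs around the braid axis. By (6.6),
$$\int_0^1\chi(F_\theta)\,d\theta=5x_1-(t_2+t_3+t_5+t_9)=(1-9A-r-3u)\,|\partial S| .$$
So Theorem 1.5 follows from the next lemma.

**6.8. Lemma.** *For generic $\theta$, we have $\chi(F_\theta)\le\chi(S)$.*

*Proof.* Let $S_0$ be a component of $S$, let $e$ be a corresponding edge of $T$, and let $\Gamma=\pi_1(S_0)$ be its stabilizer. The cover $E_0=\widetilde E/\Gamma$ is homotopy equivalent to $S_0$.

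Let $F_0\subset E_0$ be the quotient by $\Gamma$ of the preimage of the marked point of $e$. It projects homeomorphically onto a union of components of $F_\theta$. As $S_0$ varies, these unions partition $F_\theta$. So it is enough to show that $\chi(F_0)\le\chi(S_0)$.

Since $S$ is essential, $T$ has no proper invariant subtree. So $\varphi$ is onto, and $F_0$ is nonempty. It therefore has nonempty boundary.

The map $\varphi$ takes each boundary plane of $\widetilde E$ monotonically onto the axis of its stabilizer. So the preimage of the marked point meets this plane in one line if $e$ lies on that axis, and otherwise misses it. The lift of $S_0$ dual to $e$ has the same property. Thus the components of $\partial F_0$ correspond bijectively to those of $\partial S_0$. Corresponding curves are isotopic in $\partial E_0$, with matching transverse orientations.

It follows that the homotopy equivalence $E_0\to S_0$ gives a map $F_0\to S_0$ which is an orientation-preserving homeomorphism on the boundary. This map has degree one. As $F_0$ has no sphere or disc components, comparing simplicial volumes gives $-\chi(F_0)\ge-\chi(S_0)$. ∎

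This completes the proofs of Theorems 1.5 and 1.1.

## 7. What remains of the conjecture?

The failure has a single source. If the first series in (3.3) were nonzero, then $2b$ would equal $1-9A-r-3u$, which is exactly the number we reached by counting saddles. That series vanishes because its signs alternate and the maximum of the exponent lies halfway between two integers for every $n$. The next order of the expansion then takes over and lowers $2b$ by two. This is what adding one handle per sheet would do to the Euler characteristic, and Theorem 1.5 says that no essential surface is that complicated.

Our results have two limitations. First, Theorem 1.5 is proved by a limiting argument, so it does not say how large $A$ must be. Second, we have not shown that $2A$ is a boundary slope, as the counterexample does not depend on it. Nothing here contradicts the original Slope Conjecture, or the version of the strong one in which the Euler characteristic per sheet is only required to be at least $2b$.
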